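\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{amssymb,enumerate,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\e{\varepsilon}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\Div{\operatorname{div}}
\newcommand\J{\mathcal J}

\begin{document}

\begin{center}
{\bf\LARGE An h-principle for stationary varifolds\\[1mm]
and minimal surfaces of arbitrary codimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip

\begin{quote}\small
\noindent{\bf Abstract}\ \
We prove that every stationary $2$-varifold in a convex domain of $\R^n$, $n\ge3$, is a weak limit of positive multiples of smooth minimal surfaces whose boundaries leave every compact subset of the domain. The varifold need not be rectifiable. For $n\ge5$ the surfaces can be chosen embedded. In a bounded strictly convex domain they can instead be chosen complete and properly immersed. The proof joins a large number of minimal surfaces along catenoidal necks. The linearised problem is controlled only in mean square, and where this control is insufficient we attach new ends, of negligible total area.

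\smallskip
\noindent{\bf Keywords}\ \ minimal surface, complete minimal surface, stationary varifold, h-principle, catenoidal end, gluing

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\ \ Primary 53A10. Secondary 49Q05, 49Q15, 53C42
\end{quote}

\section{Introduction and main results}

\noindent
Minimal surfaces in Euclidean spaces have turned out to be far more flexible than one would expect of solutions of an elliptic system; see the monograph \cite{AFL}. Two results of this kind are the following.
\begin{itemize}
\item A conformal minimal immersion of a compact bordered Riemann surface into a convex domain can be approximated by complete proper ones (Alarc\'on, Drinovec Drnov\v sek, Forstneri\v c, and L\'opez \cite{ADFL}).
\item Complete nonflat conformal minimal immersions of an open Riemann surface satisfy a parametric h-principle (Alarc\'on and L\'arusson \cite{AL}, building on Forstneri\v c and L\'arusson \cite{FL}).
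\end{itemize}
These theorems control a surface on a compact part of its source. They do not control the whole of its intersection with a region of the target. Here we determine, up to scale and closure, how the area and the tangent planes of that intersection can be distributed.

Let $\Gr$ be the Grassmannian of $2$-planes in $\R^n$. We identify a plane with the orthogonal projection onto it. A \emph{$2$-varifold} in an open set $\Omega\subset\R^n$ is a Radon measure $V$ on $\Omega\times\Gr$. It is \emph{stationary} if
\[
\int \operatorname{tr}\big(P\circ D\xi(x)\big)\,dV(x,P)=0\quad\text{for all }\xi\in \mathscr C_c^\infty(\Omega,\R^n);
\]
see Allard \cite{Allard}. An immersed surface $X$ defines a varifold $|X|$, the image of its area measure under the map to position and tangent plane. If $X$ is minimal, then $|X|$ is stationary away from the boundary. Stationarity survives multiplication by constants and passage to weak limits. Our main theorem says that there is no other restriction.

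\begin{theorem}\label{th:main}
Let $\Omega\subset\R^n$, $n\ge3$, be a convex domain, $V$ be a stationary $2$-varifold in $\Omega$, and $K\subset\Omega$ be compact. There are connected compact bordered Riemann surfaces $M_k$, conformal minimal immersions $X_k\colon M_k\to\R^n$, and numbers $\omega_k>0$ satisfying the following conditions.
\begin{enumerate}[\rm (i)]
\item $X_k(bM_k)\cap K=\varnothing$.
\item $\omega_k\int\varphi\,d|X_k|\to\int\varphi\,dV$ for every continuous $\varphi$ supported in $K\times\Gr$.
\item If $n\ge5$, then every $X_k$ is an embedding.
\end{enumerate}
\end{theorem}

This is an h-principle in which the stationary varifolds are the formal solutions. It applies, for example, to the triple junction and to the tetrahedral cone of soap films. The factors $\omega_k$ cannot be omitted: by Simon's regularity theorem \cite{Simon}, a triple junction of multiplicity one is not a limit of smooth minimal surfaces. The theorem also applies to every diffuse measure $f(x,P)\,dx\,dP$, $f\geq 0$, whose stress tensor $\int f(x,P)P\,dP$ has zero divergence. Thus, starting from the uniform distribution, one may change the distribution of tangent planes at will inside a small ball, keeping only its barycentre at each point, and change nothing outside. No trace of unique continuation remains in the limit.

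\begin{corollary}\label{co:complete}
Let $D\subset\R^n$, $n\ge3$, be a bounded strictly convex domain with smooth boundary. Consider the complete proper conformal minimal immersions into $D$ of finite disjoint unions of bordered Riemann surfaces. The positive multiples of their varifolds are weakly dense in the set of stationary $2$-varifolds in $D$.
\end{corollary}

The closest precedent we know is Demailly's approximation of closed positive $(1,1)$-currents by multiples of divisors \cite{Demailly}. It rests on potentials, which are not available here. Drinovec Drnov\v sek and Forstneri\v c \cite{DF} used limits of minimal discs, weighted by their Green functions, to describe minimal hulls; such limits need not be stationary. Particular singular stationary varifolds, for suitably chosen metrics, have recently been constructed by gluing in \cite{DHS,DHLS}. We do not obtain embeddings for $n=3,4$, and we do not prescribe the topology or the conformal type of $M_k$.

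In Section \ref{sec:ends} we replace the mean curvature of a closed surface by many small catenoidal ends. In Section \ref{sec:balance} we approximate $V$ by a superposition of closed surfaces whose ends can be joined in pairs. Representing necks by logarithmic singularities, and locating them by balancing conditions, are ideas familiar from the work of Kapouleas \cite{Kapouleas} and Traizet \cite{Traizet}. The difficulty in our setting is that the number of pieces is not bounded in terms of the size of the necks. In Section \ref{sec:linear} we invert the linearised problem in mean square, uniformly in the number of pieces. In Section \ref{sec:proof} we solve the nonlinear problem by attaching further ends at the few places where the linear solution is too large.

\section{Surfaces with many catenoidal ends}\label{sec:ends}

\noindent
The product $a\cdot b$ on $\C^n$ is complex bilinear. For an immersion $X$, we write $A$ for the second fundamental form and $H=\Delta X$ for the mean curvature vector. The letter $C_0$ denotes constants depending only on $n$.

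\begin{lemma}\label{lem:algebra}
Let $\phi_0\in\C^n$ be close to a fixed compact set of nonzero null vectors, let $\Pi$ be the real span of $\Re\phi_0$ and $\Im\phi_0$, and let $a\in\Pi^\perp$ and $\phi_1\in\C^n$, with $|a||\phi_1|$ small. There are $\sigma\in\R^n$ and $b\in\C^n$, depending smoothly on these data, such that $\phi\cdot\phi$ has no pole whenever
\[
\phi=bz^{-2}+\sigma z^{-1}+\phi_0+\phi_1z+\cdots.
\]
Moreover, $\sigma=a+O(|a|^2|\phi_1|)$ and $b=|a|^2(\beta_0+O(|a||\phi_1|))$, where $\beta_0\in\Pi\otimes\C$ is null and $2\beta_0\cdot\phi_0=-1$. If $a\ne0$, then $b,\bar b,\sigma$ span $(\Pi\oplus\R a)\otimes\C$.
\end{lemma}

\begin{proof}
The conditions are
\begin{equation}\label{eq:poles}
b\cdot b=0,\quad b\cdot\sigma=0,\quad \sigma\cdot\sigma+2b\cdot\phi_0=0,\quad \sigma\cdot\phi_0+b\cdot\phi_1=0.
\end{equation}
Set $\sigma=a+|a|^2\tau$ and $b=|a|^2(\beta-(\beta\cdot\tau)a)$, with $\tau\in\Pi$ and $\beta\in\Pi\otimes\C$. The second condition holds, and the others follow from
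\[
\beta\cdot\beta+|a|^2(\beta\cdot\tau)^2=0,\quad 1+|a|^2|\tau|^2+2\beta\cdot\phi_0=0,\quad
\tau\cdot\phi_0+(\beta-(\beta\cdot\tau)a)\cdot\phi_1=0 .
\]
For $a=0$ this system has a nondegenerate solution with $\beta$ near $-\bar\phi_0/(2|\phi_0|^2)$. It is invariant under $(a,\tau,\phi_1)\mapsto(\lambda a,\tau/\lambda,\phi_1/\lambda)$, $\lambda>0$. The implicit function theorem completes the proof.
\end{proof}

The next lemma attaches one small end to a disc.

\begin{lemma}\label{lem:oneend}
For $(h,a)$ near $0$ in $\mathscr C^4(S^1,\R^{n-2})\times\R^{n-2}$ there is an immersed minimal surface $E(h,a)$, bounded by the graph of $h$, with the following properties.
\begin{enumerate}[\rm (a)]
\item $E(h,0)$ is the graph of a map $u_{h,0}$ on the unit disc. For $a\ne0$, $E(h,a)$ is a punctured disc with one catenoidal end, and a collar of its boundary is the graph of a map $u_{h,a}$ on $\{1/4\le|y|\le1\}$.
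\item For every $k$, the map $(h,a)\mapsto u_{h,a}\in\mathscr C^k(\{1/4\le|y|\le3/4\})$ is of class $\mathscr C^2$. Its derivative with respect to $a$ at the origin is $a\mapsto a\log|y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X'\in\mathscr C^{1,1/2}$ be a harmonic map on the closed unit disc, close to the inclusion, with $2X'_z=\phi_0+\phi_1z+\cdots$. Apply Lemma \ref{lem:algebra} to the projection of $a$ to $\Pi^\perp$, and set
\[
X=X'+\sigma\log|z|-\Re(b/z)=(X_1,X_2)\in\R^2\times\R^{n-2}.
\]
We impose the equation $X_z\cdot X_z=0$ in the space of holomorphic functions of class $\mathscr C^{0,1/2}$, and the boundary conditions $|X_1|=1$ and $X_2=h(X_1/|X_1|)$ in $\mathscr C^{1,1/2}(S^1)$. These equations are $\mathscr C^2$ in $(X',h,a)$.

At the flat disc, their linearisations in $X'$ prescribe, in order, the antiholomorphic part of the variation of $X_1$, its radial component on the circle, and the boundary values of the variation of $X_2$. So the linearisation is onto, and its kernel consists of the infinitesimal automorphisms of the disc. The implicit function theorem gives $X$ and (b). Finally, $X$ is an immersion: it is close to the flat disc for $|z|\gg|a|$, and close to a catenoid after rescaling $z$ and $X$ by $1/|a|$.
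\end{proof}

By a \emph{sheet} we mean a smooth conformal immersion $Y\colon S\to\R^n$ of a connected closed Riemann surface such that $H$ vanishes nowhere and such that no nonzero holomorphic quadratic differential $q$ satisfies $\Re(\bar q\,Y_{zz}^\perp)=0$. The latter condition says that $Y$ is not isothermic; its role in deformation theory is well known \cite{BPP}. It is automatic when $S$ is a sphere. On a sheet we set $\nu=-H/|H|$, and we denote by $\pm\kappa$, $\kappa\ge0$, the eigenvalues of the trace-free part of $A\cdot\nu$.

From now on $c>0$ is small, and
\[
\e=\sqrt c,\qquad \Lambda=\log(1/\e).
\]
Constants implied by $O$, $\lesssim$, and $\asymp$ may depend on the sheets but not on $c$.

\begin{lemma}\label{lem:manyends}
Let $Y\colon S\to\R^n$ be a sheet. For small $c$ there are points $p_j\in S$ and a conformal minimal immersion $Y_c\colon S\setminus\{p_j\}\to\R^n$ satisfying the following conditions, uniformly in $j$ as $c\to0$. Here $\ell_j=C_0^{-1}(c/|H(p_j)|)^{1/2}$.
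\begin{enumerate}[\rm (a)]
\item The discs of radius $4\ell_j$ about the points $p_j$ are disjoint, those of radius $C\e$ cover $S$, and $2\pi c\sum\delta_{p_j}\to|H|\,dA$.
\item $Y_c-Y\to0$ in $\mathscr C^1$ outside the discs of radius $\e^{3/2}$. Outside the discs of radius $\ell_j/4$ we have $|\nabla^kY_c|\lesssim\e^{2-k}$ for each $k\ge2$.
\item There are points $x_j$, planes $P_j\cong\C$, and unit vectors $\nu_j\perp P_j$, differing by $o(1)$ from the position, tangent plane, and vector $\nu$ of $Y$ at $p_j$, such that $\sum\nu_j=0$ and the end at $p_j$ is a normal graph $u_j$ over the catenoid
\begin{equation}\label{eq:catenoid}
z\longmapsto x_j+z+\frac{c^2}{4\bar z}-c\,\nu_j\log\frac{2|z|}{c},\qquad 0<|z|\le3\ell_j .
\end{equation}
We have $u_j=O(|z|^2)$, together with all derivatives in $\log z$.
\item For $|z|\asymp\e^{4/3}$ we have $u_j=\frac12B_j(z,z)+o(|z|^2)$ in the same sense. Here $B_j$ is a trace-free form with values in $P_j^\perp$, and the nonnegative eigenvalue of $B_j\cdot\nu_j$ differs from $\kappa(p_j)$ by at most $C_0|H(p_j)|$.
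\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the points.} Let $\mu=|H|\,dA$ and $m=\lfloor\mu(S)/2\pi c\rfloor$. Use the conformal metric with area form $\mu$, which is almost Euclidean at scale $\e$. Take the Voronoi cells of a maximal $20\e$-separated set. Proceeding from the leaves of a spanning tree of adjacent cells, let each cell pass a mass less than $\mu(S)/m$ to its parent, so that it retains an integer multiple of $\mu(S)/m$. Place that many well separated points near its centre. We obtain $\e/C_0$-separated points $p_j$ and a decomposition $\mu=\sum\mu_j$ into equal masses, with $\mu_j$ supported within $C_0\e$ of $p_j$.

\smallskip
\emph{Step 2: the smooth equation.} Choose Beltrami differentials $\beta_i$ dual to the holomorphic quadratic differentials. Choose tangential densities $e_l$ such that the $e_l\cdot Y_z$ form a real basis of the cokernel of $\bar\partial$ on quadratic differentials. Consider the system
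\begin{equation}\label{eq:smooth}
\Delta X\,dA=h:=-\nu(X,t)\,\mu_t+\textstyle\sum_l s_le_l,\qquad \int X_z\cdot X_z\,\beta_i=0
\end{equation}
for $(X,t,s)$ near $(Y,0,0)$, with the conformal structure of $S$ fixed. Here $t$ is a finite-dimensional parameter and $\mu_t=e^{t_0}(\Phi_t)_*\mu$ for a family of diffeomorphisms $\Phi_t$. The vector $\nu(X,t)$ is obtained by projecting a perturbation $\nu_t$ of $\nu$ to the normal space of $X$ and normalising it.

We claim that the linearisation is onto if the family in $t$ is large enough. Variations of $\mu_t$ and $\nu_t$ produce any smooth normal density. The tangential part of the first equation is $2\bar\partial(X_z\cdot X_z)=\sum s_le_l\cdot X_z$. It therefore suffices to know that the variation $2Y_z\cdot\xi_z$ of $X_z\cdot X_z$ can be any smooth quadratic differential. Tangential fields $\xi$ give the orthogonal complement of the holomorphic differentials. Normal fields give $-2Y_{zz}\cdot\xi$, and these supply the rest because $Y$ is not isothermic. By ellipticity, finitely many parameters $t$ suffice.

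Let $G$ be the Green operator of $S$. Rewrite the first equation as $X-\operatorname{mean}(X)=Gh$, $\int h=0$. Then \eqref{eq:smooth} takes the form $F=0$, where $F$ is a $\mathscr C^1$ submersion on the closure of the smooth maps in $\mathscr C^{1,1/2}$, and its first component is a compact perturbation of the identity.

\smallskip
\emph{Step 3: discretisation.} Move the points by $\Phi_t$ and use holomorphic coordinates $z$ centred at them. Introduce auxiliary unknowns $\phi_{1,j}$ with $|\phi_{1,j}|\le\e^{-1/2}$. Apply Lemma \ref{lem:algebra} to $\phi_0=2X_z(p_j)$, to $\phi_{1,j}$, and to the negative multiple $a$ of $\nu(X,t)(p_j)$ for which $|\sigma_j|=e^{t_0}\mu(S)/(2\pi m)$.

In $h$, replace $-\nu\mu_t$ by the sum of the distributions $\Delta(\sigma_j\log|z|-\Re(b_j/z))$. Cut off $e_l$ and $\beta_i$ within distance $\e^{3/2}$ of the points. Call the resulting distribution $h_c$ and set $X^\sharp=\operatorname{mean}(X)+Gh_c$. Let $X^\flat$ be $X^\sharp$ minus its singular terms, each cut off at distance $\ell_j$. Define $F_c$ as $F$, using $X-X^\flat$, $\int h_c$, and $\int X^\sharp_z\cdot X^\sharp_z\,\beta_i$.

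The sums defining $X^\flat_z$ are Riemann sums for the Cauchy kernel. By Step 1, the maps $X^\flat$ are bounded in $\mathscr C^{1,3/4}$, and $F_c\to F$ uniformly near $(Y,0,0)$. Also, $|2X^\flat_{zz}(p_j)|\lesssim\Lambda$. Let $R$ be a right inverse of $DF$. Schauder's theorem applies to the map
\[
(y,\phi_{1,j})\longmapsto\big(y-F_c((Y,0,0)+Ry),\ 2X^\flat_{zz}(p_j)\big).
\]
It gives zeros of $F_c$ converging to $(Y,0,0)$, at which $\phi_{1,j}$ is the actual Laurent coefficient of $2X^\sharp_z$.

By Lemma \ref{lem:algebra}, $X^\sharp_z\cdot X^\sharp_z$ has no poles. Pairing its $\bar\partial$-derivative with the holomorphic vector fields of $S$ gives $s=0$. It is then holomorphic and annihilated by the $\beta_i$, so it vanishes. Thus $X^\sharp$ is conformal and harmonic. After a dilation by $1+o(1)$ we have $|\sigma_j|=c$. This defines $Y_c$. Set $\nu_j=-\sigma_j/c$; the residue theorem gives $\sum\nu_j=0$.

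\smallskip
\emph{Step 4: the ends.} Normalise $|dY|=|dz|$ at $p_j$, and let $\phi_k$ be the Laurent coefficients of $2\partial_zY_c$ there. We compare the sum defining $\phi_1$ with the principal value integral representing $2Y_{zz}(p_j)$. Replacing the masses $\mu_k$ by point masses costs at most
\[
C_0|H(p_j)|+C_0\textstyle\sum_{k\ne j}c\,\ell_k\,|p_k-p_j|^{-3}+o(1)\le C_0|H(p_j)|.
\]
Replacing $\nu$ by $\nu(X,t)$ costs $o(1)$, because their difference tends to zero in H\"older norm. The higher derivatives of the regular part are absolutely convergent sums, which give $|\phi_k|\lesssim(C/\e)^{k-1}$ for $k\ge1$. This proves (a) and (b).

Write $\phi_0=\phi_0^*+\lambda\sigma+\lambda'b$ with $\phi_0^*\in\C\bar b$. By \eqref{eq:poles}, $bz^{-2}+\sigma z^{-1}+\phi_0^*$ is the derivative of a catenoid, and $\lambda=O(1)$. Replacing $z$ by $z+\lambda z^2$ makes $\lambda=0$. The constant term of $\phi\cdot\phi=0$ then gives $\lambda'b=O(c)$. After multiplying $z$ by a constant of modulus $1+o(1)$, the immersion differs from \eqref{eq:catenoid} by
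\[
\Re(\lambda'bz+\tfrac12\phi_1z^2)+O(|z|^3/\e).
\]
The first term lies in $P_j$, and the catenoid has slope $O(|z|/c)$ over $P_j$ for $|z|\ll c$. Hence the normal part of the difference is $O(|z|^2)$. Now (c) and (d) follow.
\end{proof}

\section{Balancing the ends}\label{sec:balance}

\noindent
A \emph{network} is a collection of $N$ congruent copies of surfaces $Y_c$, with $Y$ taken from a fixed finite list of sheets, together with a pairing $j\leftrightarrow j'$ of some of their ends.

\begin{proposition}\label{pr:network}
Let $V$ and $K$ be as in Theorem \ref{th:main}. Fix $\delta>0$, finitely many continuous functions supported in $K\times\Gr$, and a tolerance. There is a finite list of sheets such that, for all small $c$ and all $\eta>0$, there are networks with $N$ arbitrarily large and weights $\omega\lesssim1/N$ satisfying the following conditions.
\begin{enumerate}[\rm (a)]
\item On the given functions, $\omega\sum|Y|$ agrees with $V$ up to the tolerance. The sum is over the $N$ underlying sheets.
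\item The centres $x_j$ of the unpaired ends lie outside a fixed neighbourhood of $K$.
\item $|x_j-x_{j'}|+|P_j-P_{j'}|+|\nu_j+\nu_{j'}|<\eta$ for every pair.
\item Every pair $e$ can be ordered so that $|H(p_j)|$, $|H(p_{j'})|$, and $\kappa(p_{j'})$ are at most $\delta\kappa_e$, where $\kappa_e:=\kappa(p_j)$.
\item No copy is paired with itself, and two copies share at most one pair.
\end{enumerate}
\end{proposition}

Let $\F$ be the manifold of flags $(P,\nu)$, with $P\in\Gr$ and $\nu$ a unit vector orthogonal to $P$. We need two lemmas. The first identifies the only constraint on the distribution of the ends of a sheet.

\begin{lemma}\label{lem:null}
Let $f$ be a smooth function on $\F$ such that $\int_S f(TY,\nu)|H|\,dA=0$ for every sheet of genus zero. Then $f(P,\nu)=e\cdot\nu$ for some $e\in\R^n$.
\end{lemma}

\begin{proof}
A convex surface with support function $h$ in a $3$-space $E$ has $|H|\,dA=(\Delta h+2h)\,d\nu$. Hence $f(E\cap\nu^\perp,\nu)=e_E\cdot\nu$ for some $e_E\in E$. This settles the case $n=3$.

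In a $4$-space write $E=w^\perp$. Then $w\mapsto e_E$ is a vector field on $S^3$, even as a map to $\R^4$. Let $B$ be its covariant derivative at $w$, let $B_0$ be the trace-free symmetric part of $B$, and let $\varphi(p)=p\cdot B_0p$. Deform the unit sphere of $E$ to $p+t\varphi(p)w$. To first order, $|H|\,dA$ is unchanged, and the $3$-space of the flag at $p$ has unit normal
\[
w-t(\nabla\varphi-\tfrac12\Delta\varphi\,p)=w-t(2B_0p+\varphi p).
\]
The hypothesis gives
\[
0=\int p\cdot B(2B_0p+\varphi p)=\tfrac{8\pi}3|B_0|^2+\int\varphi^2 .
\]
So the vector field is conformal. Being even, it is the tangential part of a constant vector.

Any two $3$-spaces containing a vector $\nu$ are joined by a chain of such spaces in which consecutive terms lie in a $4$-space. Hence $e_E\cdot\nu$ is independent of $E$. As a function of $\nu$ it is linear on every $3$-space, and therefore linear.
\end{proof}

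The second lemma provides the sheet that will ensure condition (d).

\begin{lemma}\label{lem:saddle}
For every $\delta>0$ there is a sheet in $\R^3$ with disjoint compact regions $S^-$ and $S^+$ such that $|H|\le\delta\kappa$ outside $S^-$, both $|H|$ and $\kappa$ are at most $\delta\min_{S^+}\kappa$ on $S^-$, and $\int_{S^+}|H|>\int_{S^-}|H|$.
\end{lemma}

\begin{proof}
Consider a rising graph of revolution over $1\le y\le d$ whose angle of inclination has sine $f(y)/y$. Take $f=y^{-\beta}$ for $y\le d/2$, and let $f$ decrease smoothly to $0$ before $y=d$, with $|f'|\le C_0d^{-1-\beta}$. The principal curvatures are $-f/y^2$ and $f/y^2-f'/y$, with sum $-f'/y\ge0$. Together with its mirror image, the graph bounds a smooth hole through a slab. For large $d$, the slab has thickness at least $1/\beta$.

For $y\le d/2$ we have $|H|\le\beta\kappa$. On $\{y\le2\}$ we have $\kappa\ge1/8$ and $\int|H|\ge\beta$. On $\{y\ge d/2\}$ the curvatures are $O(d^{-2})$ and $\int|H|=O(d^{-\beta})$.

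Take a convex body with two flat faces of radius $R$ in the boundary planes of the slab, and with curvatures $O(\beta)$. For large $R$ it has $\int|H|=O(R)$. Make about $R^2/d^2$ disjoint holes in it. Let $S^+$ be the union of the parts $y\le2$, and let $S^-$ be the complement of the parts $y<d/2$. The required inequalities hold strictly if we choose $\beta$ small, then $d$ large, then $R$ large.

A short mean curvature flow makes the mean curvature positive. If the surface is isothermic, then the argument of its Hopf differential $Q$ is harmonic near a non-umbilic point $z=0$. A normal perturbation equal to $t\,\Re(iQ(0)z^3\bar z)$ near that point changes $\Delta\arg Q(0)$ by $12t$, and so produces a sheet.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:network}]
Choose convex bodies $W\Subset W'\Subset W''\subset\Omega$ with $K\subset\mathring W$, and assume that $0\in W$.

\smallskip
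\emph{Step 1: densities of copies.} Give $\mathrm O(n)$ and $\F$ their invariant probability measures. A function $\rho(x,R)$ on $\R^n\times \mathrm O(n)$ is regarded as a density of copies $x+RY$ of a sheet $Y$. Let $T_Y\rho$ be the density on $\R^n\times\F$ of the image of $\rho\,dx\,dR\,|H|\,dA$ under the map to position and flag. The operator $T_Y$ is $\mathrm O(n)$-equivariant and takes constants to constants.

On functions polynomial in $x$, Taylor's formula gives $T_Y=T_Y^0+T_Y^1+\cdots$, where $T_Y^k$ lowers the degree by $k$ and $T^k_{\lambda Y}=\lambda^{k+1}T_Y^k$. For a function $f$ on $\R^n\times\F$, call $\int_\F\nu f$ its \emph{force}. Since $|H|\nu=-\Delta Y$, integration by parts shows that $T^0_Y\rho$ has zero force and $T^1_Y\rho$ has force $-\Div\mathsf S_Y\rho$, where
\[
\mathsf S_Y\rho(x)=\int\rho(x,R)\Big(\int_{RY}P\,dA\Big)dR .
\]
We shall also use the following fact, which is checked on homogeneous terms. For a polynomial vector field $f$, the symmetric tensor
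\begin{equation}\label{eq:div}
\int_0^1t^n\big[x\otimes f(tx)+f(tx)\otimes x-(1-t)(\Div f)(tx)\,x\otimes x\big]\,dt
\end{equation}
has divergence $f$.

Let $Y_0$ be a very flat oblate ellipsoid of area $1$ in $\R^3\subset\R^n$. The rotations of the tensor $\int_{Y_0}P\,dA$ span the symmetric tensors, with bounds independent of the flatness. Mollify $V$, first in $x$ and then in $P$, add a small uniform density, lift to $\mathrm O(n)$, and approximate in $\mathscr C^2$ over $W''$ by a polynomial $\rho$ in $(x,R)$. If the approximations after the first are close and $Y_0$ is flat enough, then $\Div\mathsf S_{Y_0}\rho$ is as small as we wish in $\mathscr C^1$. A small correction by means of \eqref{eq:div} gives
\[
\Div\mathsf S_{Y_0}\rho=0,\qquad \rho>0\text{ over }W''.
\]
For small $\lambda$, the copies of $\lambda Y_0$ with density $\lambda^{-2}\rho$ approximate $V$ over $K$.

\smallskip
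\emph{Step 2: a surjectivity statement.} Fix $D\ge1$ and a finite set of irreducible representations of $\mathrm O(n)$. Let $\mathcal P$ and $\mathcal Q$ be the finite-dimensional spaces of functions on $\R^n\times \mathrm O(n)$ and $\R^n\times\F$ that have degree at most $D$ in $x$ and belong to these isotypic components. Choose them so that $\rho,1\in\mathcal P$. Let $\mathcal Q_0\subset\mathcal Q$ consist of the functions whose force has degree less than $D$.

By Lemma \ref{lem:null} and duality, there are sheets $Y_1,\dots,Y_m$ such that $\sum_{i\ge1} T^0_{Y_i}$ has an equivariant right inverse $I$, acting pointwise in $x$, on the functions in $\mathcal Q$ with zero force. Shrink these sheets. We claim that then
\[
T=\textstyle\sum_{i=0}^mT_{Y_i}\colon\mathcal P^{m+1}\to\mathcal Q_0
\]
is onto. Indeed, the densities $(\rho',-IT^0_{Y_0}\rho')$ are annihilated by $T^0$. After the shrinking, their total tensor $\mathsf S$ is a small perturbation of $\mathsf S_{Y_0}\rho'$, so it can be prescribed. By \eqref{eq:div}, we can thus remove the force of the leading term of any element of $\mathcal Q_0$ without raising its degree. The rest of the leading term is removed by $I$. Induction on the degree proves the claim.

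\smallskip
\emph{Step 3: making the density of ends constant.} The copies of $\lambda Y_0$ contribute $\lambda^{-1}T^0_{Y_0}\rho+T^1_{Y_0}\rho+O(\lambda)$. The first two terms have zero force. Add copies of $\lambda^2Y_i$, $i\ge1$, with the positive densities
\[
C\lambda^{-3}-\lambda^{-2}I(\lambda^{-1}T^0_{Y_0}\rho+T^1_{Y_0}\rho).
\]
Their total area is $O(\lambda)$. The combined contribution is a constant plus an element of $\mathcal Q_0$ of size $O(\lambda)$. By Step 2, we cancel the latter with copies of $Y_0,\dots,Y_m$ having densities $O(\lambda)$, made positive by adding constants $O(\lambda)$. Each density is restricted to a compact set of motions that includes all copies coming near $W'$. Fix a small $\lambda$.

Now replace each sheet $Y$ by $Y_c$, and the measure $|H|\,dA$ by $2\pi c\sum\delta_{(x_j,P_j,\nu_j)}$. The resulting operators converge to the old ones on $\mathcal P$. They still take values in $\mathcal Q_0$, because $\sum\nu_j=0$. By Step 2, a change of size $o(1)$ in the densities of $Y_0,\dots,Y_m$ makes the density of ends over $W'$ exactly equal to $f/(2\pi c)$, where $f>0$ is a constant independent of $c$. Call these the \emph{primary} ends.

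\smallskip
\emph{Step 4: pairing.} Scale the sheet of Lemma \ref{lem:saddle} by a small factor $s$, so that outside $S^-$ the function $\delta\kappa$ exceeds all values of $|H|$ and $\kappa$ on the preceding sheets. Apply Lemma \ref{lem:manyends} to it. Select as many ends in $S^+$ as there are in $S^-$. The number of remaining ends outside $S^-$ is comparable to $s/c$.

Distribute copies of this surface with the constant density for which these remaining ends have density $f/(2\pi c)$. Their sheets add area $O(s)$, so (a) is preserved for small $s$. Over $W'$, the primary ends and the remaining ends now have the same constant density in position and flag. So do the ends in $S^-$ and the selected ends. Constant densities are invariant under $\nu\mapsto-\nu$.

Approximate the densities of copies by $N$ equal point masses. Divide $W'\times\F$ into small cells. In each of the two pairing problems, reverse $\nu$ on one side. In every cell, the two numbers of ends are of order $N$ and differ by $o(N)$ as $N\to\infty$. Pass the surplus along a spanning tree of adjacent cells to a cell over $W'\setminus W$. This pairs every end over $W$ with an end in the same or an adjacent cell, proving (b)--(d).

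Finally, take $L$ copies of the whole network, indexed by $\mathbb Z/L\mathbb Z$, and let the $i$-th pair join copy $l$ to copy $l+i$. For large $L$ this gives (e).
\end{proof}

\section{A linear estimate}\label{sec:linear}

\noindent
Fix a network as in Proposition \ref{pr:network}, with $\delta$ small depending only on $n$. All constants below are independent of $N$.

\subsection*{The approximate solution}
Suppose for a moment that the two catenoids \eqref{eq:catenoid} of a pair coincide. Their parameters are related by $z'=c^2/(4\bar z)$. On the \emph{neck}
\[
\mathcal N_e=\{|z|\le2\ell_j,\ |z'|\le2\ell_{j'}\}
\]
take the graph of $u_j+u_{j'}$, cutting off $u_{j'}$ between $|z|=\ell_j$ and $|z|=2\ell_j$, and similarly for $u_j$. At an unpaired end, delete $\{|z|<\ell_j\}$. This defines an immersion $X_0$ of a compact surface $\Sigma$ with boundary. Let $\Sigma_0$ be the complement of the necks, and let $\Sigma'$ be the complement of the boundary collars $\{|z|<2\ell_j\}$.

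Let $r$ be a smooth function equal to $|z|+|z'|$ on the necks and comparable to $\e$ elsewhere, so $\e^2\lesssim r\lesssim\e$. The surface has bounded geometry at scale $r$, and all H\"older norms will be taken at this scale. The error comes from the product $|u_j||u_{j'}|/r\lesssim c^4/r$ and from the terms of size $c^4/\e^2$ that were cut off. Hence
\begin{equation}\label{eq:error}
r^2H=O(\e^6)\quad\text{with all derivatives.}
\end{equation}
In general we take $\eta=\e^{20}$ and interpolate between the two catenoids near $|z'|=2\ell_{j'}$. This does not affect \eqref{eq:error} or any estimate below.

Cover $\Sigma$, with bounded overlap, by $O(N\e^{-2})$ \emph{patches}: a neighbourhood of each neck, and discs or boundary collars of size $\asymp\e$. Take a subordinate partition of unity which varies at scale $\e$ and is constant on each neck.

\subsection*{The discs for new ends}
Let $\vartheta=\e^\gamma$ with $\gamma>0$ small, and let $d$ be a large integer. Both are fixed in Section \ref{sec:proof}. We write $a\preceq b$ for $a\lesssim(\Lambda/\vartheta)^{C_0}b$. The exponent $C_0$ is independent of $\gamma$ and $d$.

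A \emph{block} is a square array of $(d+1)^2$ disjoint discs whose radius and spacing are comparable to $\vartheta r$. Choose disjoint blocks such that every point of $\Sigma'$ lies within $O(\vartheta r)$ of one. To each disc $q$ assign a parameter $a_q\in\R^{n-2}$.

Let $\xi\colon\Sigma\to\R^n$ have small gradient. Translate the image under $X_0+\xi$ of the centre of $q$ to the origin and rescale by the radius of $q$. Near $q$, the surface becomes a small graph over the unit disc in the tangent plane of $X_0$. Let $h$ be its boundary values. With the notation of Lemma \ref{lem:oneend}, set
\[
\tilde u=\chi u_{h,a_q}+(1-\chi)u_{h,0},
\]
where $\chi$ is radial, $\chi=0$ for $|y|\le1/3$, and $\chi=1$ for $|y|\ge2/3$. Let $F_q(\xi,a_q)$ be the mean curvature vector of the graph of $\tilde u$, scaled back and transferred to $\Sigma$ by the graph projection. Note that $F_q(\xi,0)=0$.

We shall solve, on $\Sigma'$, the equation
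\begin{equation}\label{eq:Psi}
\Psi(\xi,a):=\Big[\Big(H_{X_0+\xi}-\sum_qF_q(\xi,a_q)\Big)\frac{dA_{X_0+\xi}}{dA_{X_0}}\Big]^\perp=0,
\end{equation}
where $\perp$ is the normal projection of $X_0$. Its linearisation at $0$ is
\[
\mathcal L(\xi,a)=\J\xi^\perp+\mathcal E\xi-\textstyle\sum_q\varphi_qa_q .
\]
Here $\J$ is the Jacobi operator, and \eqref{eq:error} gives $r^2|\mathcal E\xi|\lesssim\e^6(|\xi|/r+|\nabla\xi|)$. After rescaling, $\varphi_q$ differs by $o(1)$ from the radial function $\Delta(\chi\log|y|)$, whose integral is $2\pi$. Since $\mathcal L$ annihilates constant vectors $\tau$,
\begin{equation}\label{eq:translation}
r^2|\J\tau^\perp|\lesssim\e^4|\tau| .
\end{equation}

\subsection*{Norms}
On a patch, the norm of $(\xi,a)$ is
\[
\e^{-1}\sup|\xi|+|\nabla\xi|_{\mathscr C^{6,1/2}}+\max|a_q|,
\]
where the maximum is over the discs meeting the patch. A \emph{datum} is a normal section presented as $f=(\Div G)^\perp+f'$. Its norm on a patch is
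\[
|G|_{\mathscr C^{6,1/2}}+\e^{-2}|r^2f'|_{\mathscr C^{5,1/2}} .
\]
We denote by $\|\cdot\|_2$ and $\|\cdot\|_\infty$ the $\ell^2$ and $\ell^\infty$ norms over the patches. Thus
\begin{equation}\label{eq:initial}
\|\Psi(0)\|_\infty\lesssim\e^4,\qquad\|\Psi(0)\|_2\lesssim\e^3\sqrt N,
\end{equation}
and $\mathcal E$ has norm $O(\e^3)$ on each patch.

\begin{lemma}\label{lem:linear}
There is a set $J$ of at most $\lceil\e^{1/20}N\rceil$ discs such that every datum $f$ equals $\mathcal L(\xi,a)$ for some $(\xi,a)$ with $a$ supported in $J$ and
\[
\|(\xi,a)\|_2\preceq\e^{-21/20}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
We study the form $Q(v,v)=\int|\nabla^\perp v|^2-|A\cdot v|^2$ on normal sections of class $H^1$ that vanish on $b\Sigma$.

\smallskip
\emph{Step 1: sections that do not slide the necks.} On $\mathcal N_e$ use the cylindrical coordinates $(s,\theta)$ of the catenoid, with $s=0$ at the waist, and identify the normal bundle with that of the catenoid. Write $v_1$ for the component of $v$ along the unit normal of the catenoid in its $3$-space. The form of the catenoid is $\int|\nabla v|^2-2\operatorname{sech}^2(s)\,v_1^2$. The weight $\operatorname{sech}^2(s)\,ds\,d\theta$ is the area form of the Gauss sphere. The translation fields are the spherical harmonics of degree one in the first component and the constants in the other components.

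Write $v=\tau_e^\perp+v^\circ$, where $\tau_e\in\R^n$ and $v^\circ$ is orthogonal to these fields for this weight. Let $m_e$ be the weighted mean of $v_1^\circ$, and set
\[
\|v\|_e^2=\int_{\mathcal N_e}|\nabla v^\circ|^2+8\pi m_e^2 .
\]
The neck has length $O(\Lambda)$, so the mean square of $v^\circ$ on each circle is $O(\Lambda\|v\|_e^2)$. Let $\mathcal H_0$ be the space of sections for which every $\tau_e$ is orthogonal to the plane $P_e$ of its neck, with the norm
\[
\|v\|^2=\int_{\Sigma_0}(|\nabla^\perp v|^2+|v|^2)+\sum_e\|v\|_e^2 .
\]

On a neck, the coefficients of $Q$ in cylindrical coordinates differ from those of the catenoid by $O(\e)$. For $\tau\perp P_e$ we have $|\nabla^\perp\tau^\perp|\lesssim\e|\tau|$ on $b\mathcal N_e$, which has length $O(\e)$. Moreover, if $\bar v_j\in\R^n$ is the mean of $v$ on either boundary circle, then
\begin{equation}\label{eq:tau}
|\tau_e|\lesssim|\bar v_j|+\Lambda^{1/2}\|v\|_e,\qquad |\bar v_j|\lesssim|\tau_e|+\Lambda^{1/2}\|v\|_e .
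\end{equation}
Integrate by parts the terms containing $\tau_e^\perp$, use \eqref{eq:translation}, and note that $A$ is bounded on $\Sigma_0$. We find that, as a bilinear form on $\mathcal H_0$,
\[
Q=\|\cdot\|^2-16\pi\sum_em_e^2-2\sum_e\int\operatorname{sech}^2(s)\,(v_1^\circ-m_e)^2+o(1)+Z,
\]
where $Z$ is an operator with $\|Zv\|\lesssim\|v\|_{L^2(\Sigma_0)}$.

The third term has norm at most $1/3+o(1)$, since the next eigenvalue of the sphere is $6$. The sections with $v_1=(1-2|s|/\Lambda)_+$ have disjoint supports, energy $o(1)$, and $m_e=1+o(1)$. So $8\pi\sum m_e^2$ differs by $o(1)$ from the orthogonal projection onto their span, and the first two terms define a reflection up to $o(1)$. Hence $Q-Z$ is invertible on $\mathcal H_0$, with inverse of norm at most $2$.

\smallskip
\emph{Step 2: sliding the necks.} Let $\tau\in P_e$. On the side of $p_j$, the surface is a graph over $y\in P_e$. Set $D=c\,\tau\cdot y/|y|^2$. By Lemma \ref{lem:manyends}(d),
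\[
\tau^\perp=(D\nu_j-B_j(\tau,y))^\perp+o(|y||\tau|)\quad\text{for }|y|\asymp\e^{4/3}.
\]
Define $Z_\tau$ to be $\tau^\perp$ for $|y|\le\e^{4/3}$ and $D\nu_j^\perp$ for $|y|\ge2\e^{4/3}$, interpolating by a cutoff $\chi$ and cutting off to zero between $\ell_j/2$ and $\ell_j$. Do the same on the other side.

On the inner annulus, $r^2|\J Z_\tau|\lesssim\e^{4/3}|\tau|$. Between the annuli, $r^2|\J Z_\tau|\lesssim(c/|y|)^3|\tau|$. On the outer annulus, the main term of $\J Z_\tau$ is the Laplacian of the truncated function $D$. It has integral zero and size at most $C_0c\,\ell_j^{-3}|\tau|$. Green's formula gives
\[
\int D\,\Delta\big(\chi\,B_j(\tau,y)\cdot\nu_j\big)=-2\pi c\,B_j(\tau,\tau)\cdot\nu_j .
\]
Since $(c/\ell_j)^2\le C_0\delta c\kappa_e$ on both sides, we obtain, for $v\in\mathcal H_0$ and small $c$,
\begin{align*}
\big|Q(Z_\tau,Z_\tau)+2\pi c\,(B_j\cdot\nu_j+B_{j'}\cdot\nu_{j'})(\tau,\tau)\big|&\le C_0\delta\,c\kappa_e|\tau|^2,\\
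|Q(Z_\tau,v)|&\le C_0(\delta c\kappa_e)^{1/2}|\tau|\,\|v\|_e+O(\e^4\Lambda|\tau||\tau_e|).
\end{align*}
By Lemma \ref{lem:manyends}(d) and Proposition \ref{pr:network}(d), the form $B_j\cdot\nu_j+B_{j'}\cdot\nu_{j'}$ has eigenvalues of modulus at least $\kappa_e/2$.

Every section is uniquely a sum $v_0+\sum_eZ_{t_e}$ with $v_0\in\mathcal H_0$ and $t_e\in P_e$. Give the whole space the norm $\|v_0\|^2+\sum c\kappa_e|t_e|^2$. The diagonal blocks of $Q-Z$ have inverses bounded by $C_0$, and the other blocks have norm at most $C_0\sqrt\delta$. For small $\delta$, the self-adjoint operator $Q$ therefore satisfies
\begin{equation}\label{eq:garding}
\|v\|\le C\big(\|Qv\|+\|v\|_{L^2(\Sigma_0)}\big).
\end{equation}

\smallskip
\emph{Step 3: there are few small eigenvalues.} Let $\mathcal K$ be the spectral subspace of $Q$ for $[-1/(2C),1/(2C)]$. On it, $\|v\|\lesssim\|v\|_{L^2(\Sigma_0)}$.

Let $S$ be one of the $N$ components of $\Sigma_0$. Functions on $S$ extend across the holes with uniformly bounded $H^1$ norm. If the partner of an end $j$ of $S$ belongs to $S'$, then $|\bar v_{j'}|^2\lesssim\Lambda\|v\|^2_{H^1(S')}$. These components $S'$ are distinct by Proposition \ref{pr:network}(e), and $v$ vanishes at the unpaired ends. So \eqref{eq:tau} gives $\sum_{j\in S}|\bar v_j|^2\lesssim\Lambda\|v\|^2$. By the Poincar\'e inequality at scale $\e$,
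\[
\|v\|_{L^2(S)}^2\lesssim\e^2\Lambda\|v\|^2\quad\text{for every $S$ and every $v$.}
\]

Cover each sheet by a bounded number of discs of small fixed radius. By the Poincar\'e inequality, on $\mathcal K$ the sum of the squares of the means of $v$ over these discs is $\gtrsim\|v\|^2$. There are $O(N)$ such means, and each is a linear functional of squared norm $O(\e^2\Lambda)$. Taking traces gives
\[
\dim\mathcal K\lesssim\e^2\Lambda N .
\]

\smallskip
\emph{Step 4: the choice of $J$.} On each sheet choose discs $q\subset\Sigma_0$ forming a net of mesh $\e^{1/50}$. Define $v(q)\in\R^{n-2}$ by $a\cdot v(q)=(\vartheta\e)^{-1}\int\varphi_qa\cdot v$. The length of $v(q)$ is comparable to that of the mean of $v$ on the surrounding cell of the net, up to an error of $C\Lambda^{1/2}$ times the $H^1$ norm on that cell. Hence
\[
\textstyle\sum_q|v(q)|^2\lesssim\e^{-1/25}\|v\|^2,
\]
and the reverse inequality holds on $\mathcal K$.

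We use the following theorem of Avron and Boutsidis \cite{AB}, which is based on \cite{BSS}. Given $m$ linear functionals spanning the dual of a space of dimension $p$, and $p<k\le m$, one can select at most $k$ of them whose sum of squares is at least $(1-\sqrt{p/k})^2(1+\sqrt{m/k})^{-2}$ times the full sum of squares. Apply it on $\mathcal K$ to the components of the $v(q)$, with $m\asymp\e^{-1/25}N$ and $k=\lceil\e^{1/20}N\rceil\ge4\dim\mathcal K$. We get a set $J$ with $\sum_{q\in J}|v(q)|^2\gtrsim\e^{1/20}\|v\|^2$ on $\mathcal K$. The component of any $v$ orthogonal to $\mathcal K$ is $O(\|Qv\|)$. Therefore
\[
\|v\|\lesssim\e^{-1/20}\Big(\|Qv\|+\big(\textstyle\sum_{q\in J}|v(q)|^2\big)^{1/2}\Big)\quad\text{for all }v.
\]
By duality, the equation $\J v-\sum_{q\in J}\varphi_qa_q=f$ has a solution with
\begin{equation}\label{eq:weak}
\|v\|+\vartheta\e\,|a|_{\ell^2}\lesssim\e^{-1/20}\|f\|_*,
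\end{equation}
where $\|\cdot\|_*$ is the dual norm.

\smallskip
\emph{Step 5: comparison of norms.} Let $v$ be any section, and let $[v]$ be the part of $\|v\|$ carried by a patch and its neighbours. If the patch contains a neck, put $\tau=t_e+\tau_e(v_0)$. Then $|\tau|\lesssim\e^{-1}[v]$, and the root mean square of $v-\tau^\perp$ on each circle of the neck is $\preceq[v]$. On every patch we have $\int|A|\preceq\e^2$. It follows that
\[
\int|dv|\preceq\e[v],\qquad\int r^{-2}|v|\preceq\e^{-1}[v]
\]
on every patch, where $v$ is regarded as a map to $\R^n$. Thus $\|f\|_*\preceq\e\|f\|_2$.

For the solution in \eqref{eq:weak}, define $\xi$ by adding to $v$ the tangential part of $\tau$ on each neck, cut off at scale $\e$. Then $\xi^\perp=v$, and $\xi=\tau+(v-\tau^\perp)$ on the inner part of the neck. Since $r\gtrsim\e^2$, Schauder estimates give
\[
\|(\xi,a)\|_2\preceq\e^{-2}\|v\|+\|f\|_2+|a|_{\ell^2}\preceq\e^{-21/20}\|f\|_2 .
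\]
The term $\mathcal E$, of norm $O(\e^3)$, is removed by a Neumann series.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\noindent
Since $N$ is not bounded in terms of $\e$, Lemma \ref{lem:linear} gives no pointwise control. The next lemma removes an error locally, at the price of using a block.

\begin{lemma}\label{lem:absorb}
Let $h$ be a normal section supported within $O(\vartheta r)$ of a block, and set $|h|=|rh|_{\mathscr C^{5,1/2}}$. If $d$ is large enough in terms of $\gamma$, then there is $(\xi,a)$ of norm $\preceq|h|$, with $a$ supported in the block and $\xi$ supported within $O(r)$ of it, such that $\mathcal L(\xi,a)-h$ is a datum of norm $\preceq\e^3|h|$.
\end{lemma}

\begin{proof}
Use local coordinates and a local normal frame. A polynomial of degree at most $d$ in each variable is determined by its values on a square array of $(d+1)^2$ points. Convolution with $\Delta(\chi\log|y|)$ is invertible on these polynomials. So we can choose $a$, with $|a|\preceq|h|$, such that $h+\sum\varphi_qa_q$ is orthogonal to all of them.

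Solve $\J v=h+\sum\varphi_qa_q$ with zero boundary values on a disc whose radius is a small fixed multiple of $r$. The Green function is smooth off the diagonal, with uniform bounds at scale $r$. By Taylor's formula, $v/r$ and its derivatives are $\preceq\vartheta^d|h|$ on the outer half of the disc. Let $\xi$ be $v$ cut off there. The resulting error has norm $\preceq(\e^{-1}\vartheta^d+\e^3)|h|$. Take $d\ge4/\gamma$.
\end{proof}

Fix $\gamma$ so small that all factors implied by $\preceq$ in this paper are at most $\e^{-1/100}$ for small $\e$, and then fix $d$. Set
\[
t=\e^{3/2},\qquad M=\e^{-11/10},\qquad E=C\e^3\sqrt N .
\]

We first describe the nonlinear part of $\Psi$. The vector $H\,dA$ is the divergence of a smooth function of the differential of the immersion. Its contribution to $\Psi-\Psi(0)-\mathcal L$ is therefore a datum $(\Div G)^\perp$, with $G$ vanishing to second order in $\nabla\xi$. The contribution of $F_q$ is supported in the disc $q$ and vanishes when $a_q=0$. By Lemma \ref{lem:oneend}(b), it is $\mathscr C^2$ in the norms we have chosen; we measure it in the norm $|\cdot|$ of Lemma \ref{lem:absorb}. On the set where $\|(\xi,a)\|_\infty\preceq t$, both contributions are locally Lipschitz with constant $\preceq t$.

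We shall recursively construct $x_i=(\xi_i,a_i)$, starting with $x_0=0$, and increasing sets of \emph{active} blocks, starting with those that meet $J$. They will satisfy the following conditions.
\begin{enumerate}[\rm (A$_i$)]
\item $a_i$ is supported in the active blocks.
\item On $\Sigma'$ we have $\Psi(x_i)=f_i+h_i$, where $f_i$ is a datum and $h_i$ is supported in the discs of the active blocks.
\item Both $f_i$ and $h_i$ have $\ell^2$ norm at most $4^{-i}E$ and $\ell^\infty$ norm at most $2^{-i}t$.
\item $\|x_i-x_{i-1}\|_\infty\preceq2^{-i}t$ if $i\ge1$.
\end{enumerate}
For $i=0$ they hold by \eqref{eq:initial}. Suppose that they hold up to $i$.

By Lemma \ref{lem:linear}, solve $\mathcal Lx'=-f_i$ with $\|x'\|_2\le4^{-i}ME$. Call a patch \emph{bad} if the norm of $x'$ on it exceeds $2^{-i}t$. The number of bad patches is at most
\begin{equation}\label{eq:bad}
4^{-i}(ME/t)^2\lesssim4^{-i}\e^{4/5}N .
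\end{equation}
Multiply the vector field in $x'$ by the sum of the partition functions of the other patches, and discard the parameters of the discs that meet bad patches. The result $x''$ has $\|x''\|_\infty\lesssim2^{-i}t$.

The section $f_i+\mathcal Lx''$ is supported in the bad patches and the discs that meet them. Activate the blocks nearby. Split this section on $\Sigma'$ by a partition of unity at scale $\vartheta r$, and cancel each piece by Lemma \ref{lem:absorb}. Cancel each part of $h_i$ in the same way, using the block in which it is supported; this activates no new block. Let $x_{i+1}$ be the sum of $x_i$, $x''$, and these corrections. Then
\[
\|x_{i+1}-x_i\|_\infty\preceq2^{-i}t,\qquad\|x_{i+1}-x_i\|_2\preceq4^{-i}ME .
\]

The new error consists of the remainders from Lemma \ref{lem:absorb} and the change in the nonlinear part. Its $\ell^\infty$ norm is $\preceq2^{-i}t^2$, and its $\ell^2$ norm is $\preceq4^{-i}tME$. As $tM=\e^{2/5}$, the induction is closed for small $\e$.

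The limit $(\xi,a)$ solves \eqref{eq:Psi} on $\Sigma'$, and $\|(\xi,a)\|_\infty\preceq t$. The immersion $X_0+\xi$ is minimal on $\Sigma'$ outside the discs with $a_q\ne0$. Over such a disc, its graph has the same boundary values as $\tilde u$, and the two mean curvature vectors have the same projection to the normal space of $X_0$. The difference of the graphs thus solves a linear elliptic system close to the Laplace equation, with zero boundary values, and hence vanishes. We may therefore replace this graph by $E(h,a_q)$. The result is a smooth immersed minimal surface $X$. Its boundary avoids $K$, by Proposition \ref{pr:network}(b).

A patch contains $\preceq1$ discs. By \eqref{eq:bad}, the number of new ends is
\[
\preceq(\e^{1/20}+\e^{4/5})N=o(N).
\]
By the monotonicity formula, each inserted piece has bounded area in a fixed ball containing $K$. The regions $|z|,|z'|\le\e^{3/2}$ of the necks have total area $O(\e N)$. Everywhere else, $X$ is $\mathscr C^1$-close to the underlying sheets, by Lemma \ref{lem:manyends}(b) and the bound on $\xi$. Since $\omega\lesssim1/N$, the difference $\omega|X|-\omega\sum|Y|$ tends to zero on the given test functions as $c\to0$.

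Cut off the ends far from $K$. Pass to the orientation double cover and halve $\omega$. We now have finitely many compact bordered Riemann surfaces, immersed conformally and minimally. We may assume that $K$ is convex, and join their boundaries by arcs outside $K$. The Mergelyan theorem for conformal minimal immersions \cite[Theorem 3.6.1]{AFL} replaces the arcs by thin minimal bands, with an arbitrarily small $\mathscr C^1$ change elsewhere. This makes the surface connected. For $n\ge5$, every conformal minimal immersion of a compact bordered Riemann surface is a $\mathscr C^1$ limit of conformal minimal embeddings \cite[Theorem 4.1]{AFL16}. A diagonal argument over a countable dense set of test functions completes the proof of Theorem \ref{th:main}. \qed

\section{Complete surfaces}

\begin{proof}[Proof of Corollary \ref{co:complete}]
After a small dilation, we may assume that the given varifold is stationary in a convex neighbourhood of $\overline D$. Apply Theorem \ref{th:main} with $\overline D\subset\mathring K$. A small translation makes $X_k$ transverse to $bD$. Then $X_k^{-1}(\overline D)$ is a finite union of compact bordered Riemann surfaces whose boundaries are mapped to $bD$.

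By \cite[Theorem 1.2]{ADFL}, a conformal minimal immersion $M\to\overline D$ taking $bM$ to $bD$ is a uniform limit on $M$ of continuous maps whose restrictions to $\mathring M$ are complete proper conformal minimal immersions into $D$. For close approximations, the preimage of a given compact subset of $D$ stays in a fixed compact subset of $\mathring M$. There the convergence is smooth, so the varifolds converge.
\end{proof}

\end{document}
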